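\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cZ{\mathcal Z}
\newcommand\ii{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}

\begin{document}

\title[Screening of Resonances and Localization]
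{On the Screening of Resonances, \\ and Localization for Unbounded \\ Singular Random Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Localization at the bottom of the spectrum is proved, in every dimension, for
random Schr\"odinger operators whose single site distribution is any
non-degenerate law bounded from below. No regularity is assumed. No tail
condition is needed on the lattice, or in the continuum when the single site
potentials cover space. Without covering, a logarithmic moment suffices. With
covering, or with a moment of any positive order, the averaged eigenfunction
correlator decays stretched exponentially, which improves on the known bounds
even for Bernoulli couplings. The Bernoulli component of the couplings is used
to screen resonances, and no Wegner estimate enters. An application is
localization at the spectral edges for quantum site percolation.
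\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We have two aims: to free the theory of localization for singular disorder from
the assumption that the couplings are bounded, and to obtain in that theory
probability estimates of the kind available for regular distributions.

The operators in question are
\beq\label{H}
H_\omega = H_0+\sum_{\xi\in\Z^d}\omega_\xi\,u(\cdot-\xi),
\eeq
with iid couplings $\omega_\xi$ of law $\mu$. Aizenman, Germinet, Klein and
Warzel \cite[Theorem 4.2]{AGKW} obtained pure point spectrum near the lower
edge, in the continuum, for every non-degenerate $\mu$ of compact support. They
reduced the problem, by a Bernoulli decomposition, to an extension of the
theorem of Bourgain and Kenig \cite{BK}. That extension was proved by Germinet
and Klein \cite{GK}, together with exponential and dynamical localization.
(It is remarked in \cite{GK} that unbounded supports can be admitted under
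suitable tail assumptions.) On the lattice the Bernoulli problem was solved by
Carmona, Klein and Martinelli \cite{CKM} for $d=1$, by Ding and Smart \cite{DS}
for $d=2$, by Li and Zhang \cite{LZ} for $d=3$, and recently by Li, Liu and
Zhang \cite{LLZ} in general, again with an extension to compactly supported
$\mu$. For $d=1$, unbounded laws are treated under moment conditions in
\cite{CKM,Hu}.

In \cite{GK,LLZ} resonances are excluded by combining a quantitative unique
continuation principle with a bound of Sperner type. The exceptional
probabilities at scale $L$ then decay as a fixed power of $L$, which in
\cite{GK} is less than $3d/8$. Accordingly,
\beq\label{moments}
\E\Big(\sup_t\big\|\langle X\rangle^{b}e^{-\ii tH_\omega}P_I(H_\omega)\chi_0\big\|^s\Big)<\infty
\eeq
is obtained there only for $s$ below a threshold of order $1/b$.

Here localization is proved for \emph{every} non-degenerate $\mu$ bounded from
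below, provided the translates of $u$ cover space, as they do on the lattice.
Moreover \eqref{moments} holds for all $b,s>0$. For general $u$ we obtain
localization under a logarithmic moment, and \eqref{moments} for all $b,s>0$
under a moment of any positive order (Theorem~\ref{thm:main}). On the lattice
we can also treat potentials with the values $0$ and $+\infty$, that is,
quantum percolation (Theorem~\ref{thm:perc}).

The percolation model has finitely supported eigenfunctions, so that resonances
cannot be excluded. We show instead that they are \emph{screened}. Surround a
resonant region by many shells, and count the independent solutions which still
decrease outward at the $j$-th shell. This number is non-increasing in $j$, and
the Bernoulli variables in each new group of shells have a definite chance of
lowering it. Once it vanishes, the region can be ignored when solutions are
estimated outside it. In the covering case only ratios of norms on nearby shells
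enter, so no lower bound on the solutions is needed.

Several ingredients have precedents. The multiscale scheme, with contours which
avoid the resonant regions of smaller scales, goes back to Fr\"ohlich and
Spencer \cite{FS}; see also \cite{vDK}. Keeping sites free for later use is an
idea of Bourgain \cite{B,BK}, developed in \cite{DS}, and the potential is also
revealed successively in \cite{LLZ}. Closest to our probabilistic step is the
work of Imbrie \cite{I}, who uses one influential site per annulus to reduce
the number of nearly resonant eigenvalues. That argument is for lattice
potentials with many values at large disorder, and relies on an exponential
lower bound on eigenfunctions. For the passage from fixed to variable energy in
the presence of a Wegner estimate, and the use there of the rational dependence
of Green functions on the energy, see \cite{ETV,Ch}.

\section{The Model and the Main Result}

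We consider \eqref{H} on $\mathrm L^2(\R^d)$, $d\ge1$, and write
$u_\xi=u(\cdot-\xi)$. The standing assumptions are:
\begin{enumerate}
\item $H_0=-\Delta+V_{\rm per}$, with $V_{\rm per}$ real, bounded and
$\tau\Z^d$-periodic for some integer $\tau\ge1$;
\item $0\le u\in \mathrm L^\infty$ has compact support and a positive lower
bound on some ball around $0$;
\item $\mu$ is not a point mass, and its support is bounded from below.
\end{enumerate}
The \emph{lattice model} is the same operator on $\ell^2(\Z^d)$, with the
nearest neighbor Laplacian and with $u$ the indicator function of the origin.
Changing $V_{\rm per}$, we arrange that $\inf\supp\mu=\inf\sigma(H_0)=0$. Then
almost surely $\sigma(H_0)\subset\sigma(H_\omega)\subset[0,\infty)$, so the
spectrum contains an interval starting at $0$.

Let $|x|$ be the supremum norm, $\chi_x$ the indicator function of the unit
cell centered at $x\in\Z^d$, and $P_I$ the spectral projection. The
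eigenfunction correlator is defined with the trace norm:
\[
Q_I(x,y)=\sup_{|f|\le1}\|\chi_xf(H_\omega)P_I(H_\omega)\chi_y\|_1 .
\]

\begin{theorem}\label{thm:main}
There are $\nu_d<\infty$ and $\gamma>0$, depending only on $d$, with the
following property. Assume one of the two conditions
\begin{itemize}
\item[(A)] $\inf\sum_\xi u_\xi>0$, as is the case for the lattice model;
\item[(B)] $\int(\log^+t)^{\nu_d}\,\mu(dt)<\infty$.
\end{itemize}
Then there are $E_*,c>0$ such that, for $I=[0,E_*]$:
\begin{enumerate}
\item Almost surely, $H_\omega$ has pure point spectrum in $I$, the
corresponding eigenfunctions satisfy $\|\chi_y\psi\|\le C_\psi e^{-c|y|}$, and
$Q_I(x,y)\le C_{\omega,x}\,e^{-c|x-y|}$ for all $x,y$.
\item If {\rm(A)} holds, or if $\mu$ has a finite moment of some positive
order, then
\beq\label{corr}
\E\,Q_I(x,y)\le C\exp(-|x-y|^\gamma).
\eeq
\end{enumerate}
\end{theorem}

\begin{remark}
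(i) \emph{Moments.} As $Q_I$ is uniformly bounded, \eqref{corr} and Minkowski's
inequality give \eqref{moments} for all $b,s>0$. This applies in particular to
all the Anderson Hamiltonians of \cite{AGKW,GK,LLZ}.

(ii) \emph{What is left open.} We do not know whether (1) holds when both (A)
and (B) fail. The need for one of them arises in Lemma~\ref{lem:visible}. The
exponents $\nu_d$ and $\gamma$ have not been optimized, and we do not obtain
exponential decay in \eqref{corr}.
\end{remark}

\section{Bernoulli Variables, Sparse Sets and Cutoffs}\label{sec:tools}

Sites of $\Z^d$ are identified with their cells. For $A\subset\Z^d$ we write
$\|\psi\|_A=\|\chi_A\psi\|$, and $A^{(n)}$ for the set of sites within distance
$n$ of $A$. The cube of radius $n$ is $\La_n(x)=\{x\}^{(n)}$, and
$\La_n=\La_n(0)$. Paths and components refer to steps with $|x-y|=1$. Fix an
integer $r_0\ge2$ such that $u$ is supported in $\La_{r_0}$.

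We say that $(H-z)\psi=f$ \emph{on} $A$ if $\psi$ is an $H^1$ weak solution in
the interior of the union of the cells of $A$. On the lattice this means that
$\psi$ is defined on $A$ and the equation holds at each $y$ with
$\La_1(y)\subset A$. In Sections~\ref{sec:tools} and \ref{sec:screen}, the
constants $c,C$ depend on the model but not on any length scale.

\subsection{The decomposition}

Let $G$ be the inverse distribution function of $\mu$. Take $\rho>0$ so small
that $G$ is not constant on $(0,1-\rho)$. A further smallness condition,
depending on $d$ and $r_0$, appears in Lemma~\ref{lem:initial}. Set
$\omega_*=G(1-\rho)>0$. Then $\mu=\rho\mu'+(1-\rho)\mu''$, where $\mu'$ is
supported in $[\omega_*,\infty)$, and $\mu''$ is non-degenerate and supported in
$[0,\omega_*]$.

By \cite[Theorem 2.1]{AGKW}, any non-degenerate law, and so $\mu''$, is the law
of $Y(t)+\delta(t)\eta$, where $t$ is uniform in $(0,1)$, $\eta\in\{0,1\}$ is an
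independent Bernoulli variable with some parameter $p\in(0,1)$, and
$\inf\delta>0$. We may therefore generate $\omega$ as follows. Each site belongs
to the set $\Pi$ of \emph{pinned} sites with probability $\rho$, and then its
coupling is drawn from $\mu'$. Otherwise
\beq\label{decomp}
\omega_\xi=Y(t_\xi)+\delta(t_\xi)\,\eta_\xi\in[0,\omega_*].
\eeq
All these choices are independent. A \emph{configuration} is a value of all the
variables. Those other than $\eta=(\eta_\xi)$ form the \emph{background}.

\subsection{Sparse sets}

Let $\ell_0$ be a multiple of $20$, sufficiently large depending on the model,
and let
\[
\alpha=2d+13,\qquad \ell_{k+1}=\ell_k^\alpha,\qquad
N_k=2+\ell_k^{2d+9},\qquad R_k=(N_k+1)\ell_k .
\]
When $k$ is fixed, in this section and the next, we write $\ell,L,N,R$ for
$\ell_k,\ell_{k+1},N_k,R_k$. Note that $9\ell R\le L/(2\ell)$.

\begin{definition}
A set $S\subset\Z^d$ is \emph{$0$-sparse} if every self-avoiding path of
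$\ell_0/10$ sites has less than half of its sites in $S^{(2)}$. It is
\emph{$(k+1)$-sparse} if $S\subset S'\cup S''$, where $S'$ is $k$-sparse and
each $S''\cap\La_L(x)$ can be covered by $\ell$ cubes of radius $2R$.
\end{definition}

In particular, $k$-sparse sets are $(k+1)$-sparse. The next lemma shows that
contours can avoid any two sparse sets.

\begin{lemma}\label{lem:cutoff}
Let $S$ be a union of two $k$-sparse sets and let $A\ne\emptyset$ be finite.
There are a set $\Gamma\subset A^{(\ell/5)}\setminus(A\cup S)$ and a cutoff
function $0\le\zeta\le1$, equal to $1$ on $A$ and supported inside
$A^{(\ell/5)}$, such that for $|z|\le1$ and all configurations:
\begin{enumerate}
\item If $(H-z)\psi=f$ on $A^{(\ell/5)}$, then $[H,\zeta]\psi$ is supported in
$\Gamma$, and its norm is at most $C(\|\psi\|_\Gamma+\|f\|_\Gamma)$.
\item If $H'=H+D$ corresponds to another configuration, $D$ is supported in $A$,
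and $(H-z)\psi=(H'-z)\psi'=0$ on $A^{(\ell/5)}$, then
\beq\label{wronski}
|\ip{\psi'}{D\psi}|\le C\|\psi\|_\Gamma\|\psi'\|_\Gamma .
\eeq
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the components of $S^{(2)}$ have diameter at most
$\ell_k/10$. For $k=0$ this is immediate. To pass from $k$ to $k+1$, write
$S\subset S'\cup S''$, where $S'$ is a union of two $k$-sparse sets and each
$S''\cap\La_L(x)$ is covered by $2\ell$ cubes of radius $2R$. Suppose a path in
$S^{(2)}$ starts at $x$ and is stopped on reaching distance $L/10$. By the
induction hypothesis each of its points is within $\ell/10+3$ of $S''$. The path
is thus covered by $2\ell$ cubes of radius $3R$. This gives
$L/10\le2\ell(6R+1)$, which is false.

Let $A'$ be the union of $A^{(2)}$ and the components of $S^{(2)}$ which meet
it. Let $\Gamma_0$ be the set of $y$ for which $\La_1(y)$ meets both $A'$ and its
complement, and let $\Gamma=\Gamma_0^{(1)}$. If $\dist(y,S)\le1$, then
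$\La_1(y)$ lies in one component of $S^{(2)}$, so $y\notin\Gamma_0$. Hence
$\Gamma$ is located as stated. Take $\zeta=\chi_{A'}$, mollified at scale $1/4$
in the continuum. Its derivatives are supported in $\Gamma_0$, and (1) follows
from Caccioppoli's inequality, which uses only a lower bound on the potential.

For (2), we have
$\ip{\psi'}{[H,\zeta]\psi}=-\ip{\psi'}{D\psi}-2\ii\im z\,\ip{\psi'}{\zeta\psi}$.
The case $D=0$, $\psi'=\psi$ gives
$|\im z|\ip{\psi}{\zeta\psi}\le C\|\psi\|_\Gamma^2$, and likewise for $\psi'$.
Now apply (1) and the Cauchy--Schwarz inequality.
\end{proof}

We also need the simplest Carleman estimate. In the proof of
Theorem~\ref{thm:main} under (A), it serves only to exclude compactly supported
eigenfunctions.

\begin{lemma}\label{lem:carleman}
Let $\phi$ belong to the domain of $H=-\Delta+V$ and be supported in a cube of
side $n\ge1$. If $|V-z|\le v$ on $\supp\phi$, then
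$\|\phi\|\le e^{Cn^2(1+v)}\|(H-z)\phi\|$.
\end{lemma}

\begin{proof}
Say $0\le x_1\le n$ on the support, and put $g=e^{sx_1}\phi$. The symbol of
$e^{sx_1}\Delta e^{-sx_1}$ has imaginary part $-2s\xi_1$, so
$\|e^{sx_1}\Delta\phi\|\ge2s\|\partial_1g\|\ge2sn^{-1}\|g\|$. Take $s=n(1+v)$.
On the lattice, the norms $g_j$ of $\phi$ on the layers $x_1=j$ satisfy
$g_{j+1}\le(4d+v)g_j+g_{j-1}+\|(H-z)\phi\|$, and one iterates.
\end{proof}

\section{Screening at Fixed Energy}\label{sec:screen}

\subsection{The construction}

Fix a complex energy $z$. We define sets $U_k$ of \emph{unresolved} sites and
$W_k$ of \emph{hidden} sites. Solutions will be controlled only near the
remaining set
\[
T_k=\Z^d\setminus(U_k\cup W_k).
\]

Let $\ell_*=\lceil\log^2\ell_0\rceil$. A site $x$ belongs to $U_0$ if
$\La_{\ell_0}(x)$ contains either a cube of radius $\ell_*$ without pinned
sites, or a self-avoiding path of $\ell_0/10$ sites of which at least half lie
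in $\Pi^{(2r_0+2)}$. Set $W_0=\Pi^{(2r_0)}\setminus U_0$.

Suppose $U_k$ and $W_k$ are given. A \emph{cluster} is a maximal subset of $U_k$
which is connected by steps of length at most $4R$. A set is \emph{small} if it
can be covered by $\ell$ cubes of radius $10\ell$. For a small cluster $K$ and
$j\le N+2$ let
\[
B_j=K^{(j\ell)},\qquad \Sigma_j=B_j\setminus(B_{j-1}\cup W_k),\qquad
a_j(\psi)=\|\psi\|_{\Sigma_j},\qquad q_j=a_{j-1}^2-a_j^2 .
\]
The \emph{shells} $\Sigma_j$, $j\ge1$, lie in $T_k$. For $j\ge2$, let $n_j$ be
the maximal dimension of a space of solutions of $(H-z)\psi=0$ on $B_j$ on which
the Hermitian form $q_j$ is positive definite. It depends on the couplings only
through those in $B_j^{(r_0)}$.

\begin{definition}
The small cluster $K$ is \emph{screened} if $n_N=0$.
\end{definition}

(By Rellich's theorem, $n_N>0$ is an $F_\sigma$ condition on finitely many
couplings, hence measurable.) A site $x$ belongs to $U_{k+1}$ if
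$U_k\cap\La_{3L}(x)$ is not small, or if some small cluster meeting
$\La_{2L}(x)$ is not screened. Set
\[
W_{k+1}=W_k\cup\big(U_k^{(R)}\setminus U_{k+1}\big).
\]

A chain with steps at most $4R$ which is covered by $n$ cubes of radius $10\ell$
has diameter at most $5nR$, and each such cube meets at most one cluster. Thus
$|B_{N+2}|\le L^d$ for a small cluster. Also, if $x\notin U_{k+1}$, the clusters
$K$ meeting $\La_{2L}(x)$ lie in $\La_{3L}(x)$, are small and screened, and
satisfy
\beq\label{diam}
\sum_K\diam K^{(2R)}\le9\ell R\le L/(2\ell).
\eeq

Let $O_k=\bigcup_{i<k}U_i^{(R_i-r_0)}$. This set contains all the sites whose
Bernoulli variables have been inspected. The following properties follow from
the definitions by induction.
\begin{itemize}
\item[(a)] $W_k$ is $k$-sparse, and $T_{k+1}\subset T_k\setminus U_k^{(R)}$.
Consequently $T_k^{(r_0)}$ is disjoint from $O_k\cup\Pi$.
\item[(b)] Whether $x\in U_k$, or $x\in W_k$, depends only on the variables in
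$\La_{5\ell_k}(x)$.
\item[(c)] Changing $\eta$ outside $O_k$ does not change $O_k$, $U_k$ or $W_k$.
\item[(d)] Let $\cF_k$ be generated by the background, $O_k$ and
$\eta|_{O_k}$. Given $\cF_k$, the $\eta_\xi$ with $\xi\notin O_k$ are iid with
their original law. (The point is that $O_{k+1}$ is $\cF_k$-measurable.)
\end{itemize}

Set $r=\ell_0/4$, and
\[
m_0=\ell_0^{-1/4},\quad m_{k+1}=(1-2/\ell_k)m_k,\qquad
b_0=\ell_0^{1/4},\quad b_{k+1}=(1+1/\ell_k)b_k .
\]
Then $m_k\ge m_0/2$, $b_k\le2b_0$, and
$\eps_k:=e^{-m_k\ell_k}\le e^{-\sqrt{\ell_k}}$. Finally, let $\varpi(t)=e^{-t}$
if (A) holds, and $\varpi(t)=e^{-t}+\mu((e^t,\infty))$ otherwise. In both cases
$\varpi(t)\le Ct^{-\nu_d}$.

\begin{theorem}\label{thm:fixed}
Assume {\rm(A)}, or {\rm(B)} with $\nu_d\ge\alpha^2(d+2)$. For large $\ell_0$
there is $E_0\in(0,1]$ such that the following holds for $|z|\le E_0$.
\begin{enumerate}
\item For every configuration, every $k$ and every $x\in T_k$: if
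$(H-z)\psi=f$ on $\La=\La_{\ell_k}(x)$, and $f$ vanishes outside
$T_k^{(2r_0)}$, then
\beq\tag{$\mathrm P_k$}\label{P}
\|\psi\|_{\La_r(x)}\le\eps_k\max_{y\in\La\setminus W_k}\|\psi\|_y+b_k\|f\|_\La .
\eeq
\item For $k\ge1$ we have
$p_k:=\sup_x\P(x\in U_k)\le C\ell_k^{2d}\,\varpi(\ell_{k-1})$.
\end{enumerate}
\end{theorem}

\subsection{The deterministic estimate}

\begin{lemma}\label{lem:initial}
Let $E_0=c\,\ell_*^{-d-2}$, with $c$ small. If $x\in T_0$, then $H\ge2E_0$ on
functions supported in $\La_{3r}(x)$. Moreover $(\mathrm P_0)$ holds, and
$p_0\le\ell_1^{-d-1}$.
\end{lemma}

\begin{proof}
The periodic ground state $\varphi_0$ of $H_0$ is bounded above and below by
positive constants, and
$\ip{\varphi_0g}{H_0\varphi_0g}\ge c\|\nabla g\|^2$. Cover $\La_{3r}(x)$ by
disjoint cubes $Q\subset\La_{\ell_0}(x)$ of radius $\ell_*$. Each contains a
pinned site, and so a ball $B$ of fixed size (a site, on the lattice) on which
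the random potential is at least $c$. Poincar\'e's inequality gives
$\|g\|_Q^2\le C\ell_*^{d+2}(\|\nabla g\|_Q^2+\|g\|_B^2)$. Summing over $Q$
proves the first claim.

Let $H^{\rm D}$ be the Dirichlet restriction to $\La_{3r}(x)$. Apply
Lemma~\ref{lem:cutoff} with $A=\La_{2r}(x)$ and $S=W_0$. Then
$\zeta\psi=(H^{\rm D}-z)^{-1}(\zeta f+[H,\zeta]\psi)$. The Combes--Thomas bound
below the spectrum gives
\[
\|\psi\|_{\La_r(x)}\le E_0^{-1}\|f\|_\La
+CE_0^{-1}e^{-c\sqrt{E_0}\,r}\big(\|\psi\|_\Gamma+\|f\|_\La\big),
\]
which implies $(\mathrm P_0)$ for large $\ell_0$.

A given cube of radius $\ell_*$ has no pinned site with probability at most
$(1-\rho)^{\ell_*}$. A given self-avoiding path of $n=\ell_0/10$ sites has half
of them in $\Pi^{(2r_0+2)}$ with probability at most $2^n(C\rho)^{n/C}$, where
$C=C(d,r_0)$, by independence at distances exceeding $4r_0+4$. At most $3^{dn}$
such paths start at a given site. For small $\rho$, therefore,
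$p_0\le(2\ell_0+1)^d((1-\rho)^{\ell_*}+e^{-n})$, which decays faster than any
power of $\ell_0$.
\end{proof}

From now on $\kappa=L^d\eps_k$. This is smaller than any fixed power of $1/L$
when $\ell_0$ is large.

\begin{lemma}\label{lem:shell}
Assume \eqref{P}, and let $K$ be a small cluster. Let $(H-z)\psi=f$ on $B_h$,
where $h\le N+2$ and $f$ vanishes outside $T_k^{(2r_0)}$.
\begin{enumerate}
\item If $f=0$ and $q_h(\psi)\ge0$, then $a_j\le\kappa a_{j-1}$ for $2\le j<h$.
\item If $q_i(\psi)\le0$ for some $i\ge2$, then
$a_j\le\kappa a_{j+1}+4L^db_k\|f\|$ for $i\le j<h$.
\item $\ell^{d+2}\ge n_2\ge n_3\ge\dots\ge n_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=2L^db_k\|f\|$ and $2\le j<h$. Summing \eqref{P} over $x\in\Sigma_j$
gives $a_j\le\kappa\max(a_{j-1},a_j,a_{j+1})+F/2$, and hence
\[
a_j\le\kappa\max(a_{j-1},a_{j+1})+F .
\]
If $F=0$ and $a_{j+1}\le a_j$, it follows that $a_j\le\kappa a_{j-1}$. Downward
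induction proves (1). If $a_{j-1}\le a_j+2F$, it follows that
$a_j\le\kappa a_{j+1}+2F$, since $\kappa\le1/4$. Upward induction proves (2).

By (1), $q_{j+1}(\psi)>0$ implies $q_j(\psi)>0$ for solutions, so
$n_{j+1}\le n_j$. Take the cutoff for $A=B_1$, $S=W_k$, for which
$\Gamma\subset\Sigma_2$. If $\psi$ is a solution on $B_2$ with $q_2(\psi)>0$,
then $\|\zeta\psi\|\ge a_1>a_2$, and so
$\ip{\zeta\psi}{H\zeta\psi}\le C\|\zeta\psi\|^2$. By Neumann bracketing, a space
of functions supported in $B_2$ and obeying this bound has dimension at most
$C|B_2|\le C\ell^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}(1)]
Assume \eqref{P}, and let $x,\psi,f$ be as in $(\mathrm P_{k+1})$. Let
\[
\mathcal Y=\La_L(x)\setminus\big(W_k\cup U_k^{(R)}\big),
\]
so that $x\in\mathcal Y\subset T_k\setminus W_{k+1}$. We claim that for each
$y\in\mathcal Y$ with $|y-x|\le L-L/\ell$ there is $y''\in\mathcal Y$ with
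\beq\label{step}
\|\psi\|_{\La_r(y)}\le\eps_k\|\psi\|_{y''}+(1+4\kappa)b_k\|f\|,
\eeq
such that either $|y-y''|\le\ell$, or both points lie in $K^{(2R)}$ for one
cluster $K$.

Apply \eqref{P} at $y$, and let $y'$ be a point where the maximum is attained.
If $y'\in\mathcal Y$, take $y''=y'$. Otherwise $y'\in\Sigma_{N+1}$ for a
screened cluster $K$. Then $y\in B_{N+2}$, and $B_{N+2}\subset\La_L(x)$ by
\eqref{diam}. By (a), $f$ vanishes on $B_N$, so that $q_N(\psi)\le0$.
Lemma~\ref{lem:shell}(2) now yields
\[
\|\psi\|_{y'}\le a_{N+1}\le\kappa a_{N+2}+4L^db_k\|f\|
\le\|\psi\|_{y''}+4L^db_k\|f\|
\]
for some $y''\in\Sigma_{N+2}$. Since distinct clusters are more than $4R$ apart,
$y''\in\mathcal Y$. This proves the claim.

Iterate \eqref{step}, starting at $x$. By \eqref{diam}, after $n$ steps the
distance from $x$ is at most $n\ell+L/(2\ell)$. We may therefore make
$n=(1-2/\ell)L/\ell$ steps. As $\eps_k^n=\eps_{k+1}$ and
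$(1+4\kappa)b_k/(1-\eps_k)\le b_{k+1}$, we obtain $(\mathrm P_{k+1})$.
\end{proof}

\subsection{The probability of screening}

Condition on $\cF_k$ and fix a small cluster $K$. If (A) does not hold, assume
in addition the following property of the background:
\beq\label{notbig}
\omega_\xi\le e^{\ell}\qquad\text{for all }\xi\in B_{N+1}.
\eeq
Let $s\ge2$ and $h=s+\ell^2\le N$. For $s+2\le i\le h-4$ set
\[
X_i=\Sigma_i^{(r_0)},\qquad v_i(\psi)=\max_{\xi\in X_i}\|u_\xi^{1/2}\psi\| .
\]
By (a), the sites of $X_i$ are neither pinned nor in $O_k$. They also lie
outside $B_s^{(r_0)}$. The next lemma says that a decreasing solution is felt by
the sites of one of these sets.

\begin{lemma}\label{lem:visible}
If $(H-z)\psi=0$ on $B_h$ and $q_h(\psi)>0$, then $0<a_{h-2}(\psi)\le v_i(\psi)$
for some $i\in[s+2,h-4]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shell}(1), $0<a_j\le\kappa a_{j-1}$ for $2\le j<h$. Under (A)
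we have $a_i\le CL^dv_i$, and $i=h-4$ will do.

Otherwise we are in the continuum, and use interior propagation of smallness
\cite[Section 5]{ARRV}: if $(-\Delta+V-z)\psi=0$ in an open cube $\Omega$, with
$V$ real, $|V|\le C$ and $|z|\le1$, and if $B\subset\Omega'\Subset\Omega$ are a
ball and a cube, then
\[
\|\psi\|_{\Omega'}\le C'\|\psi\|_B^\theta\|\psi\|_\Omega^{1-\theta},
\]
where $C'$ and $\theta\in(0,1)$ depend only on $C$ and the sets. (Passing to
$\psi(x)e^{\sqrt z\,x_{d+1}}$ reduces this to an equation with real
coefficients.) For $x\in\Sigma_i$ no pinned site contributes to the potential on
$\La_{r_0}(x)$. Together with \eqref{P} this gives
$\|\psi\|_x\le Cv_i^\theta(\eps_ka_{i-1})^{1-\theta}$, and hence
\[
a_i\le v_i^\theta a_{i-1}^{1-\theta}.
\]
Suppose $v_i<a_{h-2}$ for all $i$ in the stated range. Then
$g_i=\log(a_i/a_{h-2})$ satisfies $g_i\le(1-\theta)g_{i-1}$ there. Apply
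Lemma~\ref{lem:carleman} to $\zeta\psi$, with the cutoff for $A=B_{h-3}$,
$S=W_k$. By \eqref{notbig}, it gives $g_{s+1}\le CL^2e^\ell\le e^{2\ell}$. Thus
$g_{h-4}\le(1-\theta)^{\ell^2-5}e^{2\ell}<1$, which contradicts
$a_{h-2}\le\kappa^2a_{h-4}$.
\end{proof}

We come to the central step. The notation $X\lesssim Y$ will mean
$X\le L^{C_d}Y$, with an exponent which depends only on $d$.

\begin{lemma}\label{lem:drop}
Condition also on $\eta$ in $B_s^{(r_0)}$, and suppose $n_s\ge1$. Then
$n_h<n_s$ with conditional probability at least $\ell^{-d-3}$.
\end{lemma}

\begin{proof}
Let $\cA=\{n_h=n_s\}$. Let $\cA_i\subset\cA$ be the event that, in addition,
there is a solution $\psi^0$ on $B_h$ with
\[
q_h(\psi^0)>0,\qquad a_{h-2}(\psi^0)\le v_i(\psi^0)=1 .
\]
By Lemma~\ref{lem:visible}, $\cA$ is the union of the $\cA_i$, of which there
are fewer than $\ell^2$. It thus suffices to prove
\beq\label{iso}
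\P(\cA_i)\le C\ell^d\,\P(\cA^c).
\eeq
We do so with $\eta$ fixed outside $X_i$. We may assume that some choice of
$\eta|_{X_i}$ lies in $\cA_i$, and we fix one such choice and its solution
$\psi^0$. By (c), all choices have the same sets $T_k$ and $W_k$.

\smallskip
\emph{Step 1: transferring a solution.} Let $H$ and $H'=H+D$ correspond to
choices $\eta$ and $\eta'$, with $\eta'\in\cA$. The potential $D$ is supported
in $T_k^{(2r_0)}\cap(B_{i+1}\setminus B_{i-2})$. Suppose $(H-z)\psi=0$ on $B_h$,
and
\beq\label{controlled}
q_h(\psi)\ge0,\qquad a_{h-2}(\psi)+v_i(\psi)\lesssim1 .
\eeq
We claim that there is a solution $\psi'$ for $H'$ on $B_h$ which also satisfies
\eqref{controlled}, and such that for all $x\in\Sigma_i$
\beq\label{transfer}
\|\psi'-\psi\|_{\La_r(x)}\le L^{C_d}\eps_k
+b_k\min\big(\|D\psi\|_{\La_\ell(x)},\|D\psi'\|_{\La_\ell(x)}\big).
\eeq

Choose an $n_s$-dimensional space $\mathcal V$ of solutions for $H'$ on $B_h$
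on which $q_h$ is positive definite. Then $q_{i-2}$ is positive definite on
$\mathcal V$ too. Let $\psi'$ be the $q_{i-2}$-orthogonal projection of $\psi$
onto $\mathcal V$, and let $\phi=\psi'-\psi$. On $B_{i-2}$ the function $\phi$
solves the homogeneous equation, and it is $q_{i-2}$-orthogonal to $\mathcal V$.
Since $n_{i-2}\le n_s$, we must have $q_{i-2}(\phi)\le0$. On $B_h$,
\beq\label{twoeq}
(H'-z)\phi=-D\psi,\qquad (H-z)\phi=-D\psi' .
\eeq
By \eqref{decomp}, $\|D\psi\|\lesssim1$. So Lemma~\ref{lem:shell}(2) gives
$a_j(\phi)\le\kappa a_{j+1}(\phi)+L^{C_d}$ for $i-2\le j<h$. On the other hand,
Lemma~\ref{lem:shell}(1), applied to $\psi$ and to $\psi'$, gives
\[
a_{h-1}(\phi)\le\kappa\big(a_{h-2}(\psi)+a_{h-2}(\psi')\big)
\le\kappa\big(2a_{h-2}(\psi)+a_{h-2}(\phi)\big).
\]
It follows that $a_{h-2}(\phi)\lesssim1$, and then that $a_j(\phi)\lesssim1$ for
$i-2\le j\le h-2$. Now \eqref{P}, applied to each equation in \eqref{twoeq},
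gives \eqref{transfer}. These bounds also yield \eqref{controlled} for $\psi'$.
Only two successive transfers are made below, so the exponents stay bounded.

\smallskip
\emph{Step 2: an influential site in a fixed cube.} Choose $\xi_0\in X_i$ with
$\|u_{\xi_0}^{1/2}\psi^0\|=1$, and $x_0\in\Sigma_i$ within distance $r_0$ of it.
Let $\eta\in\cA$ be arbitrary, and transfer $\psi^0$ to a solution $\psi$ for
$\eta$. By \eqref{transfer},
\[
1\le\|u_{\xi_0}^{1/2}\psi\|+L^{C_d}\eps_k+Cb_k\|D\psi\|_{\La_\ell(x_0)} .
\]
Hence there is $\xi\in X_i\cap\La_{2\ell}(x_0)$ with
\beq\label{infl}
\|u_\xi^{1/2}\psi\|\gtrsim1 .
\eeq

\smallskip
\emph{Step 3: flipping $\eta_\xi$ leads out of $\cA$.} Suppose not, and transfer
$\psi$ to a solution $\psi'$ for the flipped choice. We show that
\beq\label{tiny}
\|u_\xi^{1/2}\psi\|+\|u_\xi^{1/2}\psi'\|\lesssim\eps_k ,
\eeq
which contradicts \eqref{infl}. As \eqref{controlled}, \eqref{transfer} and
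\eqref{tiny} are symmetric in the two solutions, we may assume that
$D=\delta(t_\xi)u_\xi\ge0$. Apply \eqref{wronski} with $A=B_{h-2}$, $S=W_k$:
\[
|\ip{\psi'}{D\psi}|\le Ca_{h-1}(\psi)\,a_{h-1}(\psi')\lesssim\eps_k^2 .
\]
Let $x\in\Sigma_i$ be within $r_0$ of $\xi$. Let $\vartheta$ be a real cutoff,
supported inside $\La_r(x)$ and equal to $1$ on $\La_{2r_0}(x)$, with
$|\nabla\vartheta|\le C/r$. By \eqref{twoeq}, the IMS localization formula and
Lemma~\ref{lem:initial}, the difference $\phi=\psi'-\psi$ satisfies
\begin{align*}
-\re\ip{\phi}{D\psi'}&=\re\ip{\vartheta^2\phi}{(H-z)\phi}\\
&\ge\ip{\vartheta\phi}{(H-\re z)\vartheta\phi}-Cr^{-2}\|\phi\|_{\La_r(x)}^2
\ge-Cr^{-2}\|\phi\|_{\La_r(x)}^2 .
\end{align*}
Put $J=\ip{\psi'}{D\psi'}$. Using \eqref{transfer} and $\|D\psi'\|^2\le CJ$, we
get
\[
J=\re\ip{\psi}{D\psi'}+\re\ip{\phi}{D\psi'}\le L^{C_d}\eps_k^2+Cr^{-2}b_k^2J .
\]
Since $Cr^{-2}b_k^2\le C\ell_0^{-3/2}\le1/2$, we have $J\lesssim\eps_k^2$. As
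$\inf\delta>0$, this is \eqref{tiny} for $\psi'$. For $\psi$ it then follows
from \eqref{transfer}.

\smallskip
Thus every point of $\cA$ is carried into $\cA^c$ by one flip in the cube
$\La_{2\ell}(x_0)$, which does not depend on the point. This map is at most
$(4\ell+1)^d$-to-one, and changes probabilities by a bounded factor. That proves
\eqref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}(2)]
Split $[2,N]$ into $\ell^{d+2}$ groups, each consisting of $\ell^{d+5}$
intervals of length $\ell^2$. If $n_N>0$, then by Lemma~\ref{lem:shell}(3) the
sequence $n_j$ is constant and positive on one of the groups. By
Lemma~\ref{lem:drop}, given $\cF_k$, a cluster as above fails to be screened
with probability at most
\[
\ell^{d+2}(1-\ell^{-d-3})^{\ell^{d+5}}\le e^{-\ell}.
\]
If $U_k\cap\La_{3L}(x)$ is not small, it contains $\ell$ points at mutual
distances greater than $10\ell$. Using (b), and allowing for the failure of
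\eqref{notbig}, we obtain
\[
p_{k+1}\le\big((6L+1)^dp_k\big)^\ell+(4L+1)^dL^d\varpi(\ell).
\]
If $p_k\le\ell_{k+1}^{-d-1}$, this gives
$p_{k+1}\le CL^{2d}\varpi(\ell)\le\ell_{k+2}^{-d-1}$, because
$\nu_d>2d\alpha+(d+1)\alpha^2$. The induction starts with
Lemma~\ref{lem:initial}.
\end{proof}

\section{From Fixed Energy to Localization}\label{sec:loc}

Theorem~\ref{thm:fixed} gives no information deep inside the hidden set, and no
bound on the norm of the resolvent. The usual arguments for eliminating the
energy therefore do not apply. In their place we show that the resonances of two
independent regions stay apart on the scale of their own widths.

From now on $\ell_0$ is fixed, and constants may depend on it. The letter $L$
denotes an arbitrary large integer, to which $\lesssim$ now refers, and $k\ge1$
satisfies $\ell_k\le\sqrt L$. Put $m=m_0/5$ and $E_*=E_0/8$.

\subsection{Separation of resonances}

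The \emph{torus operator} is \eqref{H} on the cube $[-50\tau L,50\tau L)^d$ with
periodic boundary conditions, the configuration being extended periodically. We
write $G(z)$ for its resolvent. It has at most $CL^d(1+t)^{d/2}$ eigenvalues
below $t$.

\begin{definition}
The torus operator is \emph{good} at $z$ if $z$ is not an eigenvalue and there
is a periodic $k$-sparse set $W$ such that for all $x,y\notin W$
\[
\|\chi_xG(z)\chi_y\|\le\theta_{xy}:=
\begin{cases}e^{-mL}&\text{if $x,y$ are at least $L/2$ apart on the torus},\\
L&\text{otherwise.}\end{cases}
\]
It is \emph{fair} at $z$ if this holds with $6\theta_{xy}$ in place of
$\theta_{xy}$.
\end{definition}

\begin{lemma}\label{lem:good}
For each $|z|\le E_0$, the torus operator is good at $z$ with probability at
least $1-CL^dp_k$.
\end{lemma}

\begin{proof}
Apply the construction to the periodic configuration. By (b), with the stated
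probability $U_k=\emptyset$. In that case take $W=W_k$. By \eqref{P}, a periodic
solution of $(H-z)\psi=0$ vanishes off $W$. By Lemmas~\ref{lem:cutoff} and
\ref{lem:carleman} it then vanishes everywhere, so $z$ is not an eigenvalue.

Let $\psi=G(z)\chi_yg$, with $\|g\|=1$ and $y\notin W$. Then \eqref{P} gives
$\max_{x\notin W}\|\psi\|_x\le2b_k\le L$. If $x$ is at least $L/2$ from $y$, we
can first iterate \eqref{P} at least $L/(2\ell_k)-2$ times without a source
term. This gives $\|\psi\|_x\le e^{-mL}$.
\end{proof}

For real $E$ and $M>0$, consider the closed disc tangent to the real axis at
$E$,
\[
\cD(E,M)=\{z:\ |z-E|^2\le M^2\im z\}.
\]

\begin{lemma}\label{lem:sep}
Let $H_+$ and $H_-$ be independent torus operators. Outside an event of
probability $\lesssim p_k$, the following holds for both signs, all
$E\in[0,E_*]$ and all $M\in(0,1]$. If $H_\pm$ is fair at no point of
$\cD(E,M)$, then $H_\mp$ is fair at $E$, with a set $W$ such that
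\beq\label{mass}
\|G_\mp(E)\chi_y\|\lesssim M^{-1}\qquad\text{for all }y\notin W .
\eeq
\end{lemma}

\begin{proof}
Let $I_0=[-E_0/4,E_0/4]$. We first associate with a torus operator $H$ a set
$\cZ\subset I_0$ of $\lesssim1$ points. It will contain the endpoints of $I_0$
and the eigenvalues in $I_0$, and have the following property:
\begin{itemize}
\item[($*$)] If $J$ is a component of $I_0\setminus\cZ$ and $H$ is good at some
point of $\overline J$, then $H$ is fair throughout $J$, with one and the same
$W$.
\end{itemize}
For $E\in I_0$ let
\[
\widetilde G(E)=G(E)P_{[0,1]}(H)+\sum_{n=0}^{L^2}E^nH^{-n-1}P_{(1,\exp L^2]}(H).
\]
Then $\|G-\widetilde G\|\le e^{-mL}$, and $\widetilde G$ has rank at most
$e^{CL^2}$. Let $g_{xy}(E)$ be the Schatten norm of order $2L^3$ of
$\chi_x\widetilde G(E)\chi_y$. It lies between the operator norm and twice that
norm. Its $2L^3$-th power is a rational function of $E$, of degree $\lesssim1$.
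For each pair $x,y$ include in $\cZ$ the solutions of $g_{xy}=5\theta_{xy}$,
unless this equation is an identity. If $\|\chi_xG\chi_y\|\le\theta_{xy}$ at a
point of $\overline J$, then $\inf_Jg_{xy}\le4\theta_{xy}$. Hence
$g_{xy}<5\theta_{xy}$ throughout $J$, and ($*$) follows.

The \emph{test points} of $H$ are:
\begin{itemize}
\item the points of $\cZ$;
\item the points $\inf J+\ii|J|$, for the components $J$ of $I_0\setminus\cZ$;
\item the points $\lambda+\ii\gamma_{\lambda,y}$, where $\lambda\in I_0$ is an
eigenvalue, $y$ is a site, and
$\gamma_{\lambda,y}=\frac12E_0\|\chi_yP_{\{\lambda\}}(H)\|^2$.
\end{itemize}
There are $\lesssim1$ of them. They depend measurably on $H$ and lie in
$|z|\le E_0$. By independence and Lemma~\ref{lem:good}, outside an event of
probability $\lesssim p_k$ each of $H_+,H_-$ is good at all test points of the
other. Assume this, and suppose for instance that $H_+$ is fair nowhere in
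$\cD=\cD(E,M)$. Then no test point of $H_-$ lies in $\cD$.

In particular $E$ lies in a component $J$ of $I_0\setminus\cZ_-$. The operator
$H_+$ is good at the endpoints of $J$ but is not fair at $E$. By ($*$), $J$ must
contain a point of $\cZ_+$. At that point $H_-$ is good, so $H_-$ is fair
throughout $J$ with a single set $W$. Since $\inf J+\ii|J|\notin\cD$, we also
have $|J|\ge M^2/2$.

Let $y\notin W$, let $\lambda\in I_0$ be an eigenvalue of $H_-$, and write
$w=\gamma_{\lambda,y}$ and $\Delta=|\lambda-E|$. For $s<E<t$ in $J$ the operator
$G_-(t)-G_-(s)=(t-s)G_-(t)G_-(s)$ is nonnegative. Keeping only the contribution
of $\lambda$,
\[
\frac{(t-s)\,w}{\Delta(\Delta+t-s)}\le\|\chi_y(G_-(t)-G_-(s))\chi_y\|\le12L .
\]
Let $s,t$ tend to the endpoints of $J$, and recall that
$\lambda+\ii w\notin\cD$. We obtain
\[
w\le12L\,(\Delta+2\Delta^2/M^2)\qquad\text{and}\qquad M^2w\le\Delta^2+w^2 .
\]
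These imply $w\lesssim\Delta^2/M^2$. Indeed, if $w\le M^2/2$ this follows from
the second inequality. If $w>M^2/2$, the first gives either the claim or
$w\lesssim\Delta$, and then $M^2w\le2w^2\lesssim\Delta^2$. Consequently
\[
\|G_-(E)\chi_y\|^2\le C+C\sum_{\lambda\in I_0}
\frac{\gamma_{\lambda,y}}{|\lambda-E|^2}\lesssim M^{-2}.\qedhere
\]
\end{proof}

\subsection{Decay of generalized eigenfunctions}

Let $L_j=4^j$ and $A_j=\La_{2L_j}\setminus\La_{L_j}$, and let $k_j$ be the
largest $k$ with $\ell_k\le2^j$. For large $j$ take $L=L_j$ and $k=k_{j-1}$. Let
$H_-$ be the torus operator which uses the given configuration in $\La_{3L/2}$,
and $H_+$ the one which uses it on the rest of the torus. Their remaining
variables are fresh independent copies, so the two operators are independent.

Let $\Omega_j$ be the event provided by Lemma~\ref{lem:sep}. Since
$\ell_{k-1}^{\alpha^2}>2^{j-1}$, Theorem~\ref{thm:fixed} gives
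\beq\label{Omega}
\P(\Omega_j^c)\le L_j^{C_d}\,\varpi\big(L_j^{1/(3\alpha^2)}\big).
\eeq
We now fix $\nu_d\ge\alpha^2(d+2)$ so large that this is summable in $j$.

\begin{lemma}\label{lem:decay}
Let $j_0$ be large and suppose $\Omega_j$ occurs for all $j\ge j_0$. Let
$H_\omega\psi=E\psi$ in the weak sense, with $E\in[0,E_*]$ and
$\|\langle X\rangle^{-d}\psi\|\le1$. If $\|\chi_0\psi\|>e^{-mL_{j_0}/20}$, then
$\|\chi_y\psi\|\le e^{-c|y|}$ for all $|y|>32L_{j_0}$.
\end{lemma}

\begin{proof}
We measure $\psi$ up to sparse sets:
\[
M_j=\min_{S\ k_j\text{-sparse}}\ \max_{y\in A_j\setminus S}\|\psi\|_y\le CL_j^d .
\]
Let $S_j$ attain the minimum. If $M_j=0$, then Lemma~\ref{lem:cutoff} with
$A=\La_{L_j}$, $S=S_j$ produces a compactly supported eigenfunction, contrary to
Lemma~\ref{lem:carleman}. So $M_j>0$.

Fix $j\ge j_0$ and $L=L_j$, and put $\partial_-=M_j$ and
$\partial_+=\max(M_j,M_{j+2})$. Given a $k_{j-1}$-sparse set $W$, take the
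cutoffs $\zeta_-,\zeta',\zeta''$ of Lemma~\ref{lem:cutoff} for
\[
(A,S)=(\La_L,W\cup S_j),\quad(\La_{7L/4},W\cup S_j),\quad(\La_{16L},W\cup S_{j+2}),
\]
and let $\zeta_+=\zeta''-\zeta'$. Then $\zeta_-=1$ on $\La_L$, $\zeta_+=1$ on
$\La_{16L}\setminus\La_{2L}$, and $H_\pm$ agrees with $H_\omega$ on
$\supp\zeta_\pm$. The function $g_\pm=(H_\pm-E)\zeta_\pm\psi$ has norm
$\lesssim\partial_\pm$. It is supported off $W$, at distance at least $L/2$ from
$A_{j\pm1}$.

Suppose $H_\pm$ is fair at some $z\in\cD(E,M)$, and use the corresponding $W$.
We have $\zeta_\pm\psi=G_\pm(z)(g_\pm+(E-z)\zeta_\pm\psi)$. If $z\ne E$, then
$\|\chi_yG_\pm(z)\|^2=\|\chi_y\im G_\pm(z)\chi_y\|/\im z\le6L/\im z$ for
$y\notin W$. Since $W$ is admissible in the definition of $M_{j\pm1}$,
\beq\label{fairbound}
M_{j\pm1}\lesssim e^{-mL}\partial_\pm+M,
\eeq
and the term $M$ is absent if $z=E$.

If $\partial_\pm\le e^{mL/2}M_{j\pm1}$, then \eqref{fairbound} is false for
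$M=L^{-C_d}M_{j\pm1}\le1$, with a suitable $C_d$. So Lemma~\ref{lem:sep}
applies, and $H_\mp$ is fair at $E$. We use \eqref{fairbound} for $H_\mp$, and
\eqref{mass} in $\zeta_\mp\psi=G_\mp(E)g_\mp$, to conclude:
\beq\label{peak}
\partial_\pm\le e^{mL/2}M_{j\pm1}\quad\Longrightarrow\quad
M_{j\mp1}\lesssim e^{-mL}\partial_\mp
\ \ \text{and}\ \ \|\zeta_\mp\psi\|\lesssim\frac{\partial_\mp}{M_{j\pm1}} .
\eeq

We claim next that
\beq\label{slow}
M_{j+1}\le e^{mL_j/10}M_j\qquad\text{for all }j\ge j_0 .
\eeq
As $M_j\le CL_j^d$, this inequality cannot fail for all large $j$. If it fails
at all, it therefore fails at some $j\ge j_0$ and holds at $j+1$. For that $j$
we have $\partial_+\le e^{4mL_j/10}M_{j+1}$. Then \eqref{peak}, with the upper
sign, gives $\|\chi_0\psi\|\lesssim M_j/M_{j+1}\le e^{-mL_j/10}$. This
contradicts the hypothesis.

By \eqref{slow}, we may apply \eqref{peak} with the lower sign for every
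$j>j_0$. Its first conclusion yields
$M_{j+1}\lesssim e^{-mL_j}\max(M_j,e^{4mL_j/10}M_{j+1})$, and hence
$M_{j+1}\le e^{-mL_j/2}M_j$. For $j\ge j_0+2$ its second conclusion now gives
\[
\|\psi\|_{\La_{16L_j}\setminus\La_{2L_j}}\lesssim M_j/M_{j-1}\le e^{-mL_j/8}.
\]
These annuli cover $\{|y|>32L_{j_0}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The potential is locally bounded and uniformly bounded from below, so the
generalized eigenfunction expansion applies \cite[Section C.5]{S1}; for the
lattice see \cite[Chapter 7]{AW}. The measure
$\varsigma(\cdot)=\tr\big(\langle X\rangle^{-d}P_{(\cdot)}(H_\omega)\langle X\rangle^{-d}\big)$
satisfies $\varsigma(I)\le C$ uniformly in $\omega$. For $\varsigma$-almost
every $E$ there are weak solutions $\psi_{E,n}$ of $H_\omega\psi=E\psi$, with
$\sum_n\|\langle X\rangle^{-d}\psi_{E,n}\|^2=1$, such that
\beq\label{expansion}
\chi_xf(H_\omega)P_I(H_\omega)\chi_y
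=\int_If(E)\sum_n|\chi_x\psi_{E,n}\rangle\langle\chi_y\psi_{E,n}|\ \varsigma(dE).
\eeq

Any site can serve as the origin in Lemma~\ref{lem:decay}, with the same
constants. By \eqref{Omega} and the Borel--Cantelli lemma, almost surely, for
each choice of origin, $\Omega_j$ occurs for all large $j$. A nonzero solution
is nonzero on some cell. Taking that cell as the origin and $j_0$ large, we see
that every solution with $E\in I$ and $\langle X\rangle^{-d}\psi\in\mathrm L^2$
decays at the rate $c$. It is then an eigenfunction, and so the spectrum in $I$
is pure point.

Suppose $\Omega_j$ occurs for all $j\ge j_0$, and let
$32L_{j_0}<|y|\le128L_{j_0}$. Whether or not the lower bound on $\|\chi_0\psi\|$
in Lemma~\ref{lem:decay} holds, we obtain, with a smaller $c$,
\[
\|\chi_0\psi\|\,\|\chi_y\psi\|\le e^{-c|y|}\|\langle X\rangle^{-d}\psi\|^2 .
\]
By \eqref{expansion}, $Q_I(0,y)\le Ce^{-c|y|}$. For every configuration,
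$Q_I(x,y)\le\|\chi_xP_I\|_2\|P_I\chi_y\|_2\le C$. This completes (1), and shows
that
\[
\E\,Q_I(0,y)\le Ce^{-c|y|}+C\sum_{j\ge j_0}\P(\Omega_j^c).
\]
Under the hypothesis of (2) we have $\varpi(t)\le Ce^{-ct}$. Then \eqref{Omega}
gives \eqref{corr} with $\gamma=1/(4\alpha^2)$.
\end{proof}

\begin{remark}
\emph{A Wegner estimate.} If $\mu$ has compact support, a Wegner estimate
follows as a by-product: for $\beta\in(0,1)$ there is $\beta'>0$ such that, for
$E\in[0,E_*]$ and large $L$, the torus operator satisfies
\[
\P\big(\dist(E,\sigma(H))\le e^{-L^\beta}\big)\le e^{-L^{\beta'}} .
\]
Indeed, take the largest $k$ with $\ell_k\le L^{\beta/3}$, let
$\eps=e^{-L^\beta}$, and suppose $H$ is good at $E+\ii\eps$. A normalized
eigenfunction with eigenvalue within $\eps$ of $E$ has
$\|\psi\|_y^2\le2L\eps$ for $y\notin W$. Lemmas~\ref{lem:cutoff} and
\ref{lem:carleman} then give $\|\psi\|_x\le e^{C\ell_k^2}\sqrt{L\eps}$ for all
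$x$, which contradicts the normalization. Now apply Lemma~\ref{lem:good}. For
the one-dimensional lattice an estimate of this form is due to \cite{CKM}.
\end{remark}

\section{An Application to Quantum Percolation}

Declare the sites of $\Z^d$ open, independently, with probability
$p_{\rm o}\in(0,1)$. Let $\mathsf A$ be the adjacency operator of the nearest
neighbor graph on the open sites. Almost surely $\sigma(\mathsf A)=[-2d,2d]$.

\begin{theorem}\label{thm:perc}
For every $p_{\rm o}\in(0,1)$ there is $E_*>0$ such that $\mathsf A$ almost
surely has pure point spectrum in $\{|E|>2d-E_*\}$, and its eigenfunction
correlator in this set satisfies \eqref{corr}.
\end{theorem}

\begin{proof}
Let $H^{(n)}=-\Delta+\omega$, where $\omega_\xi=0$ at open sites and
$\omega_\xi=n\ge1$ at closed ones. We first show that $E_*$ and the constant in
\eqref{corr} can be chosen independent of $n$. Take $\rho<1-p_{\rm o}$. Then in
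\eqref{decomp} we have $Y=0$ and $\delta=n$, and $p$ does not depend on $n$. The
only place where an upper bound on $\delta$ affects the constants is
Lemma~\ref{lem:drop}, whose proof we modify.

For a solution $\psi$ corresponding to $\omega$, put
$w_\xi(\psi)=(1+\omega_\xi)|\psi(\xi)|$, and redefine
$v_i=\max_{\xi\in X_i}w_\xi$. This only increases $v_i$, so
Lemma~\ref{lem:visible} remains true. Since $\omega\psi=(\Delta+z)\psi$,
solutions for any two configurations satisfy
\beq\label{w}
|w_\xi(\psi')-w_\xi(\psi)|\le C\|\psi'-\psi\|_{\La_1(\xi)} .
\eeq
In Step 1, let $F\subset X_i$ be the set where $\eta\ne\eta'$. Choose $\psi'$
and $\phi$ as before, and replace \eqref{twoeq} by
\begin{align*}
(H'-z)(\phi+\chi_F\psi)&=(H-z)\chi_F\psi,\\
(H-z)(\phi-\chi_F\psi')&=-(H'-z)\chi_F\psi' .
\end{align*}
The corrections and the sources are supported in
$F^{(1)}\subset T_k^{(2r_0)}\cap(B_{i+1}\setminus B_{i-2})$. A site $\xi\in F$
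contributes at most $Cw_\xi(\psi)$ to those of the first equation, and at most
$Cw_\xi(\psi')$ to those of the second. The first equation gives, as before,
$a_j(\phi)\lesssim1$ for $i-2\le j\le h-2$, and
\beq\label{transfer2}
\|\phi\|_{\La_r(x)}\le L^{C_d}\eps_k+Cb_k\sum_{\xi\in F\cap\La_{2\ell}(x)}w_\xi(\psi)
\qquad(x\in\Sigma_i).
\eeq
By \eqref{w}, $\psi'$ satisfies \eqref{controlled}. The second equation then
gives \eqref{transfer2} with $w_\xi(\psi')$ in place of $w_\xi(\psi)$.

Using these bounds and \eqref{w}, Step 2 produces
$\xi\in X_i\cap\La_{2\ell}(x_0)$ with $w_\xi(\psi)\gtrsim1$. In Step 3 we have
$F=\{\xi\}$, and the same bounds give $w_\xi(\psi')\gtrsim1$. On the other hand,
by \eqref{wronski},
\[
w_\xi(\psi)\,w_\xi(\psi')=(1+n)|\psi(\xi)\psi'(\xi)|
\le2|\ip{\psi'}{D\psi}|\lesssim\eps_k^2 .
\]
This is the required contradiction, and the uniformity in $n$ follows.

By monotone convergence of forms \cite{S2}, for $f\in C_c(\R)$ the operators
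$f(H^{(n)})$ converge strongly to $f(2d-\mathsf A)\oplus0$ as $n\to\infty$. The
correlator of $2d-\mathsf A$ in the open interval $(-1,E_*)$ is a supremum over
such $f$ supported in that interval. It is therefore at most
$\liminf_nQ_I^{(n)}(x,y)$, and Fatou's lemma gives \eqref{corr}. Pure point
spectrum follows by the RAGE theorem \cite[Chapter 7]{AW}. The other edge is
covered by the unitary equivalence of $\mathsf A$ and $-\mathsf A$.
\end{proof}

\end{document}
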